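# Limit shapes and maximal dimensions for the simple modules of Hecke algebras at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the simple modules of the Hecke algebra of $S_n$ at a complex root of unity of fixed order $e$, as $n\to\infty$. For a positive proportion of the blocks, we prove that the modular Plancherel measure of the block has a limit shape, and we compute it from a hyperelliptic curve. We also prove that the largest simple module has dimension $\sqrt{n!}\,\gamma_e^{\,n/2+o(n)}$, where $\gamma_e<1$ is given by an equilibrium problem. For $e=2$ we solve this problem and find $\gamma_2=0.9593\ldots$ Both results rest on a subtraction-free formula which expresses the dimensions of a large family of simple modules through a discrete Coulomb gas.

## 1 Introduction

Let $\eta\in\mathbb C$ be a root of unity of order $e\ge2$ and let $\mathcal H_n$ be the Hecke algebra of $S_n$ with parameter $\eta$, that is, the Ariki–Koike algebra of level one. Its simple modules $D^\mu$ are labelled by the $e$-regular partitions of $n$. Write $P^\mu$ for their projective covers and $S^\lambda$ for the Specht modules.

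The labellings of the simple modules of Ariki–Koike algebras are well understood, and Jacon and Lecouvey [JL] made the bijections between them explicit. Their dimensions can be computed recursively from the canonical basis of a Fock space [LLT, A]. This recursion gives little information when $e$ is fixed and $n$ is large. Our aim is to determine, in that regime, the shape of a typical simple module and the size of the largest one.

In the semisimple case, the typical shape is the curve of Logan–Shepp and Vershik–Kerov [LS, VK]. The largest dimension is $\sqrt{n!}\exp(-(\mathfrak d+o(1))\sqrt n)$, by Aggarwal and Elboim [AE]. These results start from the hook formula, which has no known analogue for $D^\mu$. On the modular side, Rostam [R] found the limit shape of the $e$-regularisation of a Plancherel random partition, which labels one particular composition factor of $S^\lambda$. Kleshchev, Morotti and Tiep [KMT] obtained sharp lower bounds for small dimensions.

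The *modular Plancherel measure* of a block $B$ gives $\mu$ the probability
$$\dim D^\mu\dim P^\mu/\dim B$$
(compare [BDLT]). Nekrasov and Okounkov [NO] showed that, for an open set of cores of size proportional to $n$, the ordinary Plancherel measure has a limit shape governed by a curve $z+z^{-1}=P(X)$. Theorem 4.1.1 shows that the modular measure of such a block also has a limit shape, and gives it explicitly. For $e=2$ it covers the staircase cores with $x\sqrt n$ rows, where $4/\pi<x<\sqrt2$.

Theorem 5.1.1 concerns all the blocks. It states that
$$\max_\mu\dim D^\mu=\sqrt{n!}\;\gamma_e^{\,n/2+o(n)},\qquad 0<\gamma_e<1,$$
and identifies $\gamma_e$. Equivalently, the radical of $\mathcal H_n$ has codimension $n!\,\gamma_e^{\,n+o(n)}$.

We do not obtain a limit shape for the modular Plancherel measure of the whole algebra. That measure is carried by blocks with small cores, which Theorem 4.1.1 does not reach. We also do not treat positive characteristic, and in higher level we obtain only the remark at the end of §5.1.

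Our starting point is the formula for Rouquier blocks of Chuang–Tan and Leclerc–Miyachi [CT, LM]. It holds, as does its extension by Tan [T], when the *sizes* of the components of the $e$-quotient are bounded by the gaps between the runners. This allows only weights $O(\sqrt n)$. We show that the dual formula holds when the *numbers of rows* are so bounded, which allows weights proportional to $n$. The dual formula has signs, and we remove them by means of a Nikishin system [NS]. Nikishin structures attached to banded Toeplitz matrices occur in [DK, DL], and the matrices we use are products of the whirls of [LP].

Section 2 extends the Rouquier formula, and Section 3 proves the positive formula. Sections 4 and 5 contain the two applications.

## 2 Simple modules labelled by multipartitions

### 2.1 Background on the Fock space

We identify the Fock space with the ring of symmetric functions, the Schur functions being orthonormal. Let $G_\mu=\sum_\lambda d_{\lambda\mu}s_\lambda$ be its canonical basis at $v=1$. The $G_\mu$ are the characters of the indecomposable tilting modules of the $\eta$-Schur algebras. We use the following facts [A, D, VV].

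1. We have $d_{\mu\mu}=1$ and $d_{\lambda\mu}\in\mathbb N$. If $d_{\lambda\mu}\neq0$, then $\lambda\trianglelefteq\mu$ and $\lambda,\mu$ have the same $e$-core.
2. The divided powers $E_i^{(k)},F_i^{(k)}$ have nonnegative integer matrices in the basis $(G_\mu)$. The operator $\sum_iF_i$ is multiplication by $p_1$.
3. We have $p_1^n=\sum\dim D^\mu\,G_\mu$, summed over the $e$-regular $\mu$. For these, $d_{\lambda\mu}=[S^\lambda:D^\mu]$.
4. In $m$ variables, $G_{\mu+(1^m)}=u_1\cdots u_mG_\mu$.

We display $\lambda$ on the abacus by beads at the positions $l_i=\lambda_i+m-i$. The position $er+e-j$, with $1\le j\le e$, has *level* $r$ and lies on *runner* $j$. Thus the runners are numbered from right to left.

Given $\mathbf m=(m_1,\dots,m_e)\in\mathbb N^e$, put $n_j=m_j+\dots+m_e$ and $m=\sum_jn_j$. The *core of $\mathbf m$* is the $e$-core with $n_j$ beads on runner $j$. It does not depend on $m_e$, which we may enlarge at will.

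Take alphabets $Y_1,\dots,Y_e$ and set $Z_j=Y_j\sqcup\dots\sqcup Y_e$. Let $\lambda$ have the core of $\mathbf m$ and $e$-quotient $(\lambda^1,\dots,\lambda^e)$. Put
$$\Phi(s_\lambda)=\varepsilon(\lambda)\prod_js_{\lambda^j}(Z_j),$$
where $\varepsilon(\lambda)$ is the sign of the permutation sorting the beads by runner, normalised to be $1$ on the core. For a multipartition $\nu=(\nu^1,\dots,\nu^e)$, let $\chi_\nu(f)$ be the coefficient of $\prod_as_{\nu^a}(Y_a)$ in $\Phi(f)$. We call $\nu$ *admissible* if $\ell(\nu^a)\le m_a$ for all $a$.

For admissible $\nu$ we may compute $\chi_\nu$ with $|Y_a|=m_a$. Then $\Phi$ factors through symmetric polynomials in $m$ variables. We identify these with $\bigwedge^m\mathbb C[u]$ by $s_\lambda\mapsto u^{l_1}\wedge\dots\wedge u^{l_m}$. Write $f(u)=\sum_ju^{e-j}f^{(j)}(u^e)$, and let $V$ denote the Vandermonde product. By Laplace expansion,
$$\Phi(f_1\wedge\dots\wedge f_m)\prod_jV(Z_j)=\pm\det\big(f_i^{(j)}(z)\big),\tag{1}$$
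where the rows are indexed by the pairs $(j,z)$ with $z\in Z_j$. The right side vanishes on partitions with another core.

Let $B_{j,k}$ be the derivation of the wedge space which multiplies $f^{(j)}$ by $z^k$. It moves one bead by $k$ levels on runner $j$, and it corresponds under (1) to multiplication by $p_k(Z_j)$.

Suppose that $m_1,\dots,m_{e-1}$ are large compared with the size of $\nu$, and let $\mu$ have quotient $\nu$. The Rouquier formula [LM, Corollary 10] is
$$d_{\lambda\mu}=\sum_{\beta,\delta}\prod_{a=1}^ec^{\nu^a}_{\beta^a\delta^a}\,c^{\lambda^a}_{\beta^a(\delta^{a-1})'},\qquad\delta^0=\delta^e=\emptyset.\tag{2}$$
In this case $\varepsilon(\lambda)=\prod_j(-1)^{(j-1)|\lambda^j|}$. Since $Y_a=Z_a-Z_{a+1}$, formula (2) says that $\Phi(G_\mu)=\pm\prod_as_{\nu^a}(Y_a)$.

### 2.2 Extension of the Rouquier formula

The next statement is suggested by the theory of extremal weight modules [BN]. Its proof is the $\mathfrak{sl}_2$-reflection argument of [CR], carried out in the Grothendieck group.

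**Proposition 2.2.1.** *If $\nu$ is admissible, there is a partition $\mu(\nu)$ such that $\pm\chi_\nu$ is the coordinate function of $G_{\mu(\nu)}$.*

**Proof.** This holds when the $m_a$ are large. It therefore suffices to deduce it for $\mathbf m$ from the case where one $m_a$ is increased by $1$. We regard all negative positions as occupied.

Let $j<j'$, and consider the derivation which moves a bead from runner $j$ to runner $j'$ on the next level. In (1), it replaces a row $(j',z)$ by $z$ times the row $(j,z)$. The latter is already present, since $Z_{j'}\subset Z_j$. Hence $\chi_\nu$ vanishes on the image of this derivation.

Now increase by one the level of every position on the runners $1,\dots,a$. This preserves quotients, so it carries $\chi_\nu$, up to sign, to the functional for the larger $\mathbf m$. Up to a translation of $\mathbb Z$, it is a product of $a(e-a)$ exchanges of adjacent residues $i,i+1$. Each exchange moves a runner $j\le a$ past the next level of a runner $j'>a$.

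Let $\chi$ and $\chi'$ be the transported functionals before and after one exchange. We have just seen that $\chi F_i=0$. The space on which $\chi$ is defined has $\mathfrak{sl}_2$-weight $k=n_j-n_{j'}+1>0$. The exchange acts on it as $\pm\exp(F_i)\exp(-E_i)\exp(F_i)$. With suitable signs, therefore,
$$\chi'=\chi E_i^{(k)},\qquad\chi=\chi'F_i^{(k)}.$$

Suppose that $\chi'$ is a coordinate function. By fact 2, $\chi$ is a sum of coordinate functions $\chi_1,\dots,\chi_r$, and each satisfies $\chi_sF_i=0$. Each $\chi_sE_i^{(k)}$ is then a nonempty sum of coordinate functions. Their total is $\chi'$, so $r=1$. ∎

Call $\lambda$ *separated* if $\ell(\lambda^a)+\lambda_1^{a+1}\le m_a$ for all $a<e$.

**Corollary 2.2.2.** *Let $\lambda$ be separated and $m_e$ large. Then $d_{\lambda\mu}=0$ unless $\mu=\mu(\nu)$ for an admissible $\nu$, and $d_{\lambda\mu(\nu)}$ is given by (2).*

**Proof.** Expand the functional $\langle s_\lambda,\cdot\rangle$ in the basis $(\chi_\nu)$. Up to sign, its coefficients are the sums (2). If such a sum is nonzero, then $\ell(\nu^a)\le\ell(\lambda^a)+\lambda_1^{a+1}$, so $\nu$ is admissible. ∎

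### 2.3 The partition $\mu(\nu)$

A partition $\kappa$ is *nested* if the beads of each level occupy the runners $1,\dots,a$, for some $a\geq0$ depending on the level. Let $r_1>r_2>\cdots$ be its nonempty levels and $a_1,a_2,\dots$ their numbers of beads. Put $m_a=\#\{s:a_s=a\}$.

**Lemma 2.3.1.** *We have $\kappa=\mu(\nu)$, where the parts of $\nu^a$ are the numbers*
$$ar_s-\sum_{s'>s}\min(a,a_{s'})\qquad(a_s=a).$$

These have the form of the vacancy numbers of Kerov, Kirillov and Reshetikhin.

**Proof.** Attach a variable $z_s\in Y_{a_s}$ to the level $r_s$, and let $\lambda\trianglelefteq\kappa$. A monomial of the determinant (1) for $s_\lambda$ comes from a splitting of the beads of $\lambda$ into groups. Group $s$ has one bead on each runner $1,\dots,a_s$, and the exponent of $z_s$ is the sum of their levels.

By dominance, each partial sum of these exponents is at most the corresponding partial sum of the $a_sr_s$. Since the parts of $\kappa$ are constant on each level, equality throughout forces $\lambda=\kappa$ and the splitting by levels. So the determinant for $G_\kappa$ has leading monomial $\prod_sz_s^{a_sr_s}$.

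In particular $\Phi(G_\kappa)\ne0$, and $\Phi(G_\kappa)=\pm\prod_as_{\nu^a}(Y_a)$ by Proposition 2.2.1. Dividing by the leading monomial of $\prod_jV(Z_j)$ gives $\nu$. ∎

A sequence of partitions has *limit shape* $\bar\nu$ if the functions $x\mapsto\nu_{\lceil tx\rceil}/t$ tend to $\bar\nu$ in $L^1$ as the scale $t$ tends to infinity.

**Proposition 2.3.2.** *Suppose that $\nu^e=\emptyset$. For $a<e$, suppose that $m_a/t\to\bar m_a$, that $\nu_1^a=O(t)$, and that $\nu^a$ has limit shape $\bar\nu^a$. For $r\ge0$, let $(q_1(r),\dots,q_e(r))$ be the maximiser of the strictly concave function*
$$rq_e-\frac12\sum_{a=1}^e(q_a-q_{a-1})^2-\sum_{a<e}\int_0^{\bar m_a}\big(q_a-\bar\nu^a(x)\big)^+dx,\qquad q_0=0.$$
*Then $\mu(\nu)$ has a limit shape, whose completed graph is the curve*
$$r\longmapsto\Big(\sum_{a<e}a\bar m_a-er+q_e(r),\;q_e(r)\Big).$$

**Proof.** Take $m_e=0$. Suppose that $\nu$ is obtained from $\tilde\nu$ by adding or removing a node in component $a$. By the Pieri rule, $G_{\mu(\nu)}$ occurs in $(B_{a,\pm1}-B_{a+1,\pm1})G_{\mu(\tilde\nu)}$. (For a removal, first multiply by $(u_1\cdots u_m)^e$ and use fact 4.) Hence some Schur function in this vector has a label dominating $\mu(\nu)$. So the partial sums of $\mu(\nu)$ exceed those of $\mu(\tilde\nu)$ by at most $e$. It thus suffices to treat one sequence $\nu$ with the given limit.

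The maximiser satisfies
$$q_a=ar-\sum_{b<e}\min(a,b)N_b,$$
where $N_a=q_{a-1}-2q_a+q_{a+1}$ lies between the measures of $\{\bar\nu^a<q_a\}$ and $\{\bar\nu^a\le q_a\}$ in $[0,\bar m_a]$. By the discrete maximum principle, the $q_a$ are nondecreasing in $r$. So are the $N_a$: use their formula where $q_a$ is constant, and the two bounds otherwise. Moreover $\sum_aN_a=r-q_1$ has slope at most $1$.

We can therefore choose nested partitions, with the given $\mathbf m$, having $tN_a(r)+o(t)$ levels with $a$ beads among their first $tr$ levels. By Lemma 2.3.1, their multipartitions have limit $\bar\nu$. Counting beads and gaps in the first $tr$ levels gives the stated curve. ∎

## 3 A positive formula

Fix $\varphi(u)=\prod_{i=1}^N(1+y_iu)$, with $y_i>0$ and $N$ a positive multiple of $e$. We compute the coefficient of $G_{\mu(\nu)}$ in $\prod_j\varphi(u_j)$.

### 3.1 The zeros of the principal minors

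Let $g(z)$ be the matrix of multiplication by $\varphi(u)$ in the basis $u^{e-1},\dots,u,1$ over $\mathbb C[z]$, where $z=u^e$. Let $\Delta_a$ be its leading $a\times a$ minor, with $\Delta_0=1$. For $a<e$, replacing row $a$ by row $a+1$ in this minor gives a minor $b_a$. Replacing column $a$ by column $a+1$ gives $c_a$.

Write $g=g_-g_+$, with $g_-$ lower triangular and $g_+$ upper unitriangular. Then $(g_+)_{a,a+1}=c_a/\Delta_a$. The matrix $g(0)$ is upper unitriangular. As $z\to\infty$, the matrix $z^{-N/e}g(z)$ tends to an invertible lower triangular matrix, so $g_+(z)\to1$.

**Lemma 3.1.1.** *Put $z=(-1)^{a-1}x$. Then $\Delta_a=\prod_{y\in\mathcal Y_a}(1+yx)$ for a multiset $\mathcal Y_a$ of positive numbers, and $\mathcal Y_e=\{y_i^e\}$. For $a<e$, the elements of $\mathcal Y_a$ are distinct, and*
$$\frac{c_a}{\Delta_a}=\sum_{y\in\mathcal Y_a}\frac{\rho_a(y)}{1+yx},\qquad\rho_a(y)>0,\qquad\sum_y\rho_a(y)=\varphi'(0).$$

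**Proof.** Up to sign, $\Delta_a$ is the determinant of the linear system
$$v_j^i=v_j^{i-1}+y_iv_{j+1}^{i-1}\quad(1\le i\le N,\ 1\le j\le e),\qquad v^i_{e+1}=zv_1^i,$$
with $v_j^0=0$ for $j>a$ and $v_j^N=0$ for $j\le a$. Let $\mathsf L=(y_k1_{k<i})_{i,k}$ and $\mathsf U=(y_k1_{k\ge i})_{i,k}$. The vectors $v_j=(v_j^0,\dots,v_j^{N-1})$ satisfy $v_j=\mathsf Lv_{j+1}$ for $j>a$ and $v_j=-\mathsf Uv_{j+1}$ for $j\le a$. Eliminating them gives
$$\Delta_a=\det(1+x\,\mathsf L^{e-a}\mathsf U^a).$$
The matrix $\mathsf L^{e-a}\mathsf U^a$ is totally nonnegative, so its eigenvalues are nonnegative.

Append a letter $y_{N+1}=\epsilon$. The old matrix is the leading principal submatrix of the new one, so their eigenvalues weakly interlace [P, Chapter 5]. The new minor is $\Delta_a+\epsilon b_a+O(\epsilon^2)$. Hence $b_a/\Delta_a$ has only simple poles, with residues of one sign.

At a zero $s$ of $\Delta_a$, the Desnanot–Jacobi identity gives
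$$b_a(s)c_a(s)=-\Delta_{a-1}(s)\Delta_{a+1}(s)<0,\tag{3}$$
because the zeros of $\Delta_{a\pm1}$ lie on the opposite half-line. So the zero is simple, and the residues of $c_a/\Delta_a$ are nonzero and of one sign. This function vanishes at infinity and equals $\varphi'(0)$ at $0$. ∎

### 3.2 The Coulomb gas

Let $d_j$ be the number of positions $0,\dots,m-1$ on runner $j$, and put $k_a=\sum_{j\le a}(n_j-d_j)$. Consider tuples $S$ of subsets $S_a\subset\mathcal Y_a$ with $|S_a|=k_a$, so that $S_e=\emptyset$. Define
$$\Omega(S)=\prod_{a<e}\frac{V(S_a)^2\prod_{y\in S_a}y^{1+d_a-d_{a+1}}\rho_a(y)}{\prod_{y\in S_a,\,y'\in S_{a+1}}(y+y')},\qquad H_a=\mathcal Y_a\setminus S_a.$$

**Theorem 3.2.1.** *For admissible $\nu$, the coefficient of $G_{\mu(\nu)}$ in $\prod_j\varphi(u_j)$ is*
$$\sum_S\Omega(S)\prod_{a=1}^es_{(\nu^a)'}(H_a).$$

**Proof.** Apply (1) to the wedge of the $\varphi(u)u^i$, for $0\le i<m$. The rows are the linear forms $(gf)_j(z)$, with $z\in Z_j$, on the space of polynomial vectors $f$ with $\deg f_j<d_j$. Put $R=g_+f$. Row operations replace these forms by the $R_j(z)$ and produce the factor $\prod_a\prod_{z\in Y_a}\Delta_a(z)$.

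The poles of $R_a$ lie at the zeros $s$ of $\Delta_a$, and
$$\operatorname{Res}_sR_a=\operatorname{Res}_s(c_a/\Delta_a)\,R_{a+1}(s).$$
Indeed, $\Delta_a$ times row $a$ of $g_+$ is a polynomial combination of the first $a$ rows of $g$. At $s$, its first $a+1$ entries are $(0,\dots,0,c_a(s))$. Since $\Delta_{a+1}(s)\ne0$, it equals $c_a(s)$ times row $a+1$ of $g_+(s)$.

Set $\hat R_a(w)=w^{d_a-1}R_a(1/w)$. This is regular at $0$, since $g_+(\infty)=1$ and the $d_j$ differ by at most $1$. Therefore
$$\hat R_a(w)=Q_a(w)\pm\sum_{y\in\mathcal Y_a}\frac{y^{1+d_a-d_{a+1}}\rho_a(y)}{w-(-1)^ay}\,\hat R_{a+1}\big((-1)^ay\big),\qquad\hat R_e=Q_e,$$
where $Q_a$ is a polynomial of degree less than $d_a$. Its coefficients are the first Taylor coefficients of $R_a$ at $0$. So the map $f\mapsto Q$ has determinant $\pm1$.

Expand the wedge of the forms $\hat R_1(w)$, for $w\in Z_1^{-1}$. A contributing term contains all the coefficients of $Q_1$, since these occur in no other row. It also contains the forms $\hat R_2(-y)$, for $y$ in a subset $S_1$ of size $k_1$. Continue with $\hat R_2$, and so on.

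Write $\tilde S_a=(-1)^aS_a$ and $A_a=Z_a^{-1}\cup\tilde S_{a-1}$, with $S_0=\emptyset$. Apart from the residues, step $a$ contributes the Cauchy–Vandermonde determinant
$$\pm V(A_a)V(\tilde S_a)\Big/\prod_{w\in A_a,\ \zeta\in\tilde S_a}(w-\zeta),$$
whose sign does not depend on $S$. Multiply these contributions and return to the variables $z$. The extra power of a variable $z\in Y_a$ is
$$\sum_{j\le a}(d_j-1)-\sum_{j\le a}(n_j-1)+k_a=0.$$
We obtain
$$\Phi\Big(\prod_j\varphi(u_j)\Big)=\pm\sum_S\Omega(S)\prod_a\ \prod_{z\in Y_a,\ y\in H_a}\big(1+(-1)^{a-1}yz\big).$$
The dual Cauchy identity and Proposition 2.2.1 give the result up to sign. The coefficient is nonnegative, because tensor products of exterior powers are tilting modules. ∎

From now on we take $\varphi(u)=(1+tu/N)^N$. As $N\to\infty$, the product $\prod_j\varphi(u_j)$ tends to $\exp(tp_1)$, and the power sums of $\mathcal Y_e$ tend to $0$. So only multipartitions with $\nu^e=\emptyset$ survive. For these, with $n=|\mu(\nu)|$,
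$$\frac{t^n}{n!}\dim D^{\mu(\nu)}=\lim_{N\to\infty}\sum_S\Omega(S)\prod_{a<e}s_{(\nu^a)'}(H_a).\tag{4}$$
The estimates below allow $N$ to grow arbitrarily fast with $t$. We choose it so large that the errors in (4) are negligible, and omit the limit.

## 4 The modular Plancherel measure of a block

### 4.1 The limit shape

Let $P(X)=X^e-eAX^{e-2}+\cdots$ be a real polynomial such that $P^2-4$ has $2e$ distinct real roots. Let $X_1(\theta)>\dots>X_e(\theta)$ be the solutions of $P(X)=2\cos\theta$. They are real analytic in $\theta$ and fill disjoint intervals $I_1,\dots,I_e$. Put
$$\xi_{j,k}=\frac1{2\pi e}\int_0^{2\pi}X_j(\theta)\cos k\theta\,d\theta,\qquad h_{a,k}=(-1)^{ka+1}\sum_{j\le a}\xi_{j,k},$$
so that $h_{0,k}=h_{e,k}=0$. For $1\le a<e$, define
$$J_a(w)=\sum_{k\ge1}h_{a,k}w^k+\sum_{k\ge1}\Big(2h_{a,k}-(-1)^k(h_{a-1,k}+h_{a+1,k})\Big)w^{-k}.$$
For a partition $\kappa$, let $C_r(\kappa)$ be the sum of the $r$-th powers of the contents of its nodes.

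**Theorem 4.1.1.** *Let $t=\sqrt{n/A}$. Let $B_n$ be a block of $\mathcal H_n$ with the core of $\mathbf m$, where $m_a/t\to\xi_{a,0}-\xi_{a+1,0}$ for $a<e$. Draw $\mu$ from the modular Plancherel measure of $B_n$.*

*With probability tending to $1$, we have $\mu=\mu(\nu)$ for an admissible $\nu$ with $\nu^e=\emptyset$. For all $r\ge0$ and $a<e$,*
$$\frac{C_r\big((\nu^a)'\big)}{t^{r+2}}\longrightarrow\frac1{(r+1)(r+2)}\oint_{|w|=1}J_a(w)^{r+2}\frac{dw}{2\pi iw}$$
*in probability. These moments determine limit shapes $\bar\nu^a$. The partition $\mu$ converges in probability to the shape which Proposition 2.3.2 attaches to them.*

**Example 4.1.2.** Let $e=2$. Then $P=X^2-2A$ with $A>1$. The core is a staircase with $m_1$ rows, where
$$\frac{m_1}{\sqrt n}\to\frac1{2\pi}\int_0^{2\pi}\sqrt{2+2A^{-1}\cos\theta}\,d\theta.$$
This limit takes every value in $(4/\pi,\sqrt2)$. We have $J_1=\sum_kh_{1,k}(w^k+2w^{-k})$.

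### 4.2 Typical Specht modules

In this subsection all partitions have the core of $\mathbf m$. Put
$$v(\lambda)=\frac{t^{|\lambda|}\dim S^\lambda}{|\lambda|!}=t^{|\lambda|}\frac{V(l)}{\prod_il_i!},\qquad v_n=\sum_{|\lambda|=n}v(\lambda)s_\lambda.$$
Rescale positions by $X=(l-m)/t$. Let $\varrho_j(X)$ be the proportion of $\theta$ for which $X_j(\theta)>X$.

Call a sequence of partitions *good* if, for each $j$, the density of beads on runner $j$ tends weakly to $\varrho_j$, and this runner is full before and empty after an $o(1)$-neighbourhood of $I_j$. Good partitions are separated for large $t$.

We shall use a residue formula. Let $\Pi(x)=\prod_i(x-l_i)$, and let $h$ be a nonzero multiple of $e$. Moving the bead $l_i$ to $l_i+h$ multiplies $v(\lambda)$, with the sign of the wedge included, by
$$\frac1h\operatorname*{Res}_{x=l_i}K_h(x),\qquad K_h(x)=t^h\frac{x!}{(x+h)!}\,\frac{\Pi(x+h)}{\Pi(x)}.\tag{5}$$

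The limit shape in the next lemma is that of [NO]. We also need the absence of stray beads, and we need it at fixed size.

**Lemma 4.2.1.** *Let $n'/t^2\to A$. For the measure proportional to $v(\lambda)^2$ on partitions of $n'$, there are sets of probability $1-o(1)$ all of whose sequences are good.*

**Proof.** We first show that $\|v_{k-e}\|\le C\|v_k\|$ for $k=O(t^2)$. The function $\Pi(x+1)/((x+1)\Pi(x))$ is the Cauchy transform of Kerov's transition measure, which has mean $m-1$ and variance $|\lambda|$. The function $K_e$ is $t^e$ times a product of $e$ of its shifts. Hence $|K_e(m+it)|\ge c>0$. By partial fractions and (5),
$$\sum_{\lambda^+}v(\lambda^+)\ge c't\,v(\lambda),$$
where $\lambda^+$ runs over the additions of an $e$-rim hook. There are only $O(t)$ ways to add or remove such a hook. Multiplying by $v(\lambda)$, summing, and applying Cauchy–Schwarz proves the claim.

Suppose that $\lambda$ has a row or column longer than $Mt/2$, with $M$ large. Then we can remove a rim hook of length $h\ge Mt/4$ divisible by $e$, leaving $\lambda^-$. The module $S^\lambda$ of $S_{n'}$ occurs in the module induced from $S^{\lambda^-}$ and a hook representation of $S_h$. Thus $v(\lambda)\le v(\lambda^-)(2t)^h/h!$. By the claim, these $\lambda$ have total probability $o(1)$. We may now take $m=Mt+O(1)$.

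There remain $\exp(O(t))$ partitions. If the density of beads tends to $\varrho$, then $t^{-2}\log v(\lambda)$ tends to
$$\frac12\iint\log|X-X'|\,\varrho(X)\varrho(X')\,dX\,dX'-\int(X+M)\big(\log(X+M)-1\big)\varrho(X)\,dX.$$
This functional is concave at fixed mass. Let $U$ be its first variation at $\varrho=\frac1e\sum_j\varrho_j$. Let $z(X)$ be the solution of $z+z^{-1}=P(X)$ with $|z|\ge1$. Then $z\sim X^e$ and $\arg z(X+i0)=\pi\sum_j\varrho_j(X)$. Consequently
$$\int\frac{\varrho(X')\,dX'}{X-X'}-\log(X+M)=-\frac1e\log z(X).\tag{6}$$
So $U'=-\frac1e\log|z|$. The function $U$ is constant on each $I_j$ and strictly decreasing elsewhere.

The core fixes the mass on runner $j$, and this mass tends to that of $\varrho_j$. Since $\varrho_j=1$ before $I_j$ and $\varrho_j=0$ after it, any competitor has nonpositive first variation. Equality in the functional forces agreement with $\varrho_j$ outside $I_j$, and also forces the same total density. Hence $(\varrho_j)$ is the unique maximiser, and the densities converge in probability.

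For such $\lambda$, moving one bead from $X$ to a gap $X'$ multiplies $v(\lambda)$ by
$$\exp\big(t(U(X')-U(X))+o(t)\big).$$
This is uniform, because the beads are distinct integers.

Suppose that runner $j$ has a bead at distance at least $\epsilon$ after $I_j$, or a gap that far before it. Exchange it with a gap, or a bead, of that runner in $I_j$. This gains a factor $\exp(ct)$ and lowers the size by an amount of order $t$. Restore the size by a bounded number of forward moves on runner $1$ inside $I_1$, each of small length proportional to $t$. Such moves exist because $\varrho_1$ is strictly decreasing on $I_1$, and they cost $\exp(o(t))$. The resulting map has fibres of polynomial size. So these partitions have probability $o(1)$. ∎

**Lemma 4.2.2.** *Let $n'/t^2\to A$. Then $\|v_{n'-e}\|/\|v_{n'}\|\to1$. For fixed $k\ne0$,*
$$\|B_{j,k}v_{n'-ek}-t\xi_{j,k}v_{n'}\|=o(t)\|v_{n'}\|.$$

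**Proof.** Let $\lambda$ be good. In $K_{-ek}$, the factors from the full part of each runner telescope. By (6), $K_{-ek}(m+tX)$ tends to $z(X)^k$, uniformly on a contour surrounding $I_j$ alone. The poles inside come from runner $j$.

By (5) and an integration by parts, the coefficient of $s_\lambda$ in $B_{j,k}v_{n'-ek}$ is $v(\lambda)$ times
$$-\frac t{ek}\oint z^k\frac{dX}{2\pi i}+o(t)=t\xi_{j,k}+o(t).$$
The operators $B_{j,k}$ have norm $O(t)$ on the spaces concerned, and $B_{j,-k}$ is the adjoint of $B_{j,k}$. Compute $\langle v_{n'},B_{1,1}v_{n'-e}\rangle$ in the two possible ways, using Lemma 4.2.1. Since $\xi_{1,1}>0$, the ratio of norms tends to $1$.

For the last assertion, restrict $v_{n'-ek}$ to its good part, at a cost $o(t)\|v_{n'}\|$. The image of that part is supported on good partitions. So $B_{j,k}v_{n'-ek}$ has negligible norm outside such partitions, and on them the estimate above applies. ∎

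### 4.3 Proof of Theorem 4.1.1

The modular Plancherel measure is the second marginal of the measure proportional to $\dim S^\lambda\,d_{\lambda\mu}\dim D^\mu$. The first marginal is proportional to $v(\lambda)^2$, so we may condition $\lambda$ to be good. Then $\mu=\mu(\nu)$ by Corollary 2.2.2. By (2), each $\nu^a$ has $O(t)$ rows and columns.

By (4), we can adjoin the random alphabets $H=(H_a)$, with joint weight
$$v(\lambda)\,\Omega(S)\,d_{\lambda\mu(\nu)}\prod_{a<e}s_{(\nu^a)'}(H_a).$$
Here we put $H_0=H_e=\emptyset$. Formula (2) gives
$$\Theta(s_\lambda):=\sum_\nu d_{\lambda\mu(\nu)}\prod_as_{(\nu^a)'}(H_a)=\prod_{j=1}^es_{\lambda^j}(H_{j-1}|H_j),$$
where $p_k(H_{j-1}|H_j)=p_k(H_{j-1})-(-1)^kp_k(H_j)$. Moreover $\sum_S\Omega(S)\Theta(s_\lambda)=v(\lambda)$.

*The alphabets.* For good $\lambda$ and fixed $k$, we have
$$p_k(H_{j-1}|H_j)\,\Theta(s_\lambda)=(-1)^{k(j-1)}\Theta(B_{j,k}s_\lambda).$$
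By Lemma 4.2.2, all joint moments of the $p_k(H_{j-1}|H_j)/t$ tend to those of the constants $(-1)^{k(j-1)}\xi_{j,k}$. Solving for $p_k(H_a)$ gives
$$p_k(H_a)/t\to h_{a,k}\quad\text{in every }L^p,\ p<\infty.\tag{7}$$
The same holds uniformly for all sizes $n-O(t)$.

As the $X_j$ are analytic, $|h_{a,k}|\le C\delta_0^k$ for some $\delta_0<1$. Fix $\delta\in(\delta_0,1)$, and let $H_a^-$ consist of the letters of $H_a$ which are at most $\delta$. By (7) with $k$ large, there are only $o(t)$ other letters in probability, and (7) remains true for $H_a^-$.

Fix $a$ and write $\kappa=(\nu^a)'$. Use the branching rule
$$s_\kappa(H_a)=\sum_{\kappa^-}s_{\kappa^-}(H_a^-)\,s_{\kappa/\kappa^-}(H_a\setminus H_a^-)$$
to adjoin a random partition $\kappa^-$. The shape $\kappa/\kappa^-$ is a union of $o(t)$ horizontal strips, so it has $o(t^2)$ nodes. It suffices to prove the moment formula for $\kappa^-$.

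*The moments.* Regard $C_r$ as an operator, diagonal on Schur functions. Its standard expression in the boson–fermion correspondence [OP, §2] is
$$C_r=\frac1{(r+1)(r+2)}\,[w^0]:\!\Big(\sum_{k\ge1}p_kw^k+p_k^\perp w^{-k}\Big)^{r+2}\!:\ +\ \text{shorter terms}.$$
Both $C_r$ and $C_r^2$ are sums of normally ordered monomials
$$p_{k_1}\cdots p_{k_s}\,p^\perp_{k'_1}\cdots p^\perp_{k'_{s'}},\qquad k=\sum k_i=\sum k_i',\tag{8}$$
of bounded length, with coefficients bounded by a polynomial in $k$. The longest terms of $C_r^2$ are given by the square of the leading symbol of $C_r$.

To compute the expectations of $C_r(\kappa^-)$ and of its square, we apply these operators to $\Theta(s_\lambda)$ in the alphabet $H_a^-$. We then sum with weight $v(\lambda)\Omega(S)$ and divide by $(1+o(1))\|v_n\|^2$.

The alphabet $H_a$ occurs in two factors of $\Theta(s_\lambda)$. Thus $p_k^\perp$ acts on $s_\lambda$ as
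$$(-1)^{k-1}(-1)^{k(a-1)}B_{a,-k}+(-1)^{ka}B_{a+1,-k}.$$
This operator keeps good partitions good. On them it has norm $O(t)$, uniformly in $k$, and it vanishes unless $k=O(t)$. For fixed $k$, Lemma 4.2.2 allows us to replace it by $t$ times
$$2h_{a,k}-(-1)^k(h_{a-1,k}+h_{a+1,k}).$$
By (7) at size $n-ek$ and Cauchy–Schwarz, we may likewise replace $p_{k_i}(H_a^-)$ by $th_{a,k_i}$. So a fixed monomial (8) contributes $t^{s+s'}$ times the product of the corresponding coefficients of $J_a$, up to $o(t^{s+s'})$.

It remains to dominate the sum over monomials. We have $p_k(H_a^-)\le\delta^{k-1}p_1(H_a)$. By Cauchy–Schwarz and (7), the contribution of (8) is therefore at most
$$Ct^{s+s'}\delta^k\,\frac{\|v_{n-ek}\|}{\|v_n\|}\le Ct^{s+s'}\big(\delta+o(1)\big)^k.$$
Dominated convergence applies. The mean of $C_r(\kappa^-)/t^{r+2}$ has the stated limit, and its variance tends to $0$.

The rescaled diagrams lie in a fixed box, so their content moments determine a limit shape. Proposition 2.3.2 completes the proof. ∎

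**Remarks.**

(i) The limit of $(m_a/\sqrt n)_{a<e}$ determines $P$. Indeed, by Lemma 4.2.1 it determines $\bigcup_jI_j$ up to scale, and this set has capacity $1$. By invariance of domain, these limits fill an open subset of $\mathbb R^{e-1}$. The algebra $\mathcal H_n$ has on the order of $n^{(e-1)/2}$ blocks, so the theorem covers a positive proportion of them.

(ii) When $P$ tends to the Chebyshev polynomial $2T_e(X/2)$, the intervals $I_j$ join and $\lambda$ acquires the classical limit shape. We expect the corresponding limit of our shapes to govern the modular Plancherel measure of all of $\mathcal H_n$. We have not proved this.

## 5 The largest simple modules

### 5.1 The equilibrium problem

For $1\le a<e$, consider the measure on $(0,\infty)$ given by
$$d\tau_a=\frac{\sin(\pi a/e)}{\pi e}\,y^{-1-1/e}\,dy.$$
Let $\mathcal A$ be the set of tuples of finite measures $0\le\alpha_a\le\tau_a$, of finite logarithmic energy, whose masses $\bar k_a$ satisfy
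$$\bar m_a:=2\bar k_a-\bar k_{a-1}-\bar k_{a+1}\ge0,\qquad\alpha_0=\alpha_e=0.$$
Put
$$W(\alpha)=\sum_a\iint\log|y-y'|\,d\alpha_a\,d\alpha_a-\sum_a\iint\log(y+y')\,d\alpha_a\,d\alpha_{a+1},$$
$$\Gamma(\bar m,\psi)=\sup_\sigma\Big\{\iint\log|1+yx|\,d\psi(y)\,d\sigma(x)+\frac12\iint\log|x-x'|\,d\sigma\,d\sigma\Big\},$$
where $\sigma$ runs over the positive measures of mass $\bar m$ on the unit circle.

**Theorem 5.1.1.** *The largest dimension of a simple $\mathcal H_n$-module is $b(n)=\sqrt{n!}\,\gamma_e^{\,n/2+o(n)}$, where $0<\gamma_e<1$ and*
$$\frac{\gamma_e}2=\max_{\alpha\in\mathcal A}\Big\{W(\alpha)+\sum_{a<e}\Gamma(\bar m_a,\tau_a-\alpha_a)\Big\}.\tag{9}$$

**Proof.** We first show that $t^{-2}\log\mathcal Z(t)$ tends to the right side of (9), where
$$\mathcal Z(t)=\sum_\mu\dim D^\mu\,\frac{t^{|\mu|}}{|\mu|!}.$$

*Reduction to the partitions $\mu(\nu)$.* The terms with $|\mu|\ge3t^2$ contribute $O(1)$. An $e$-regular partition of smaller size has at most $2et$ rows. Fix $K\ge2e$ and a multiple $m$ of $e$ with $0\le m-Kt<e$.

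Starting from $G_\mu$, apply an operator $F_i$ which moves a bead within its level and does not kill $G_\mu$. Choose a canonical basis constituent of the result, and repeat. Each step increases by $1$ the sum of the residues of the beads, taken in $\{0,\dots,e-1\}$. So the process stops after at most $(e-1)m$ steps, at some $G_\kappa$.

By fact 1, all these $F_i$ kill $s_\kappa$, so $\kappa$ is nested. By facts 2 and 3, $\kappa$ is $e$-regular and $\dim D^\mu\le\dim D^\kappa$. Lemma 2.3.1 and (4) now give
$$\mathcal Z(t)=\exp(O(t\log t))\sum_{\mathbf m}\sum_S\Omega(S)\prod_{a<e}\ \sum_{\ell(\nu)\le m_a}s_{\nu'}(H_a),\tag{10}$$
where $\sum_aam_a=m$. Here all the $d_j$ are equal, and $m_a=2k_a-k_{a-1}-k_{a+1}$.

*The sets $\mathcal Y_a$.* Diagonalise $g(z)$. The minor $\Delta_a(z)$ is a combination, with fixed positive coefficients of sum $1$, of the products of $\varphi(u)$ over $a$ distinct $e$-th roots $u$ of $z$. The minors $b_a,c_a$ are similar combinations, with coefficients locally bounded on $\mathbb C^\times$.

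Let $U_a(z)$ be the sum of the $a$ largest real parts of these roots. All three minors are at most $\exp(tU_a+o(t))$ in modulus, locally uniformly. For $z=(-1)^{a-1}x$ with $x>0$, a single product dominates, so
$$\frac1t\log\Delta_a\to U_a=\frac{\sin(\pi a/e)}{\sin(\pi/e)}\,x^{1/e}=\int\log(1+yx)\,d\tau_a(y).$$
Thus the counting measure of $\mathcal Y_a$, divided by $t$, tends vaguely to $\tau_a$. The bound $\Delta_a\le\exp(atx^{1/e})$ shows that at most $CtR^{-1/e}$ of its elements exceed $R$.

At a zero $s$ of $\Delta_a$ we have $U_{a-1}+U_{a+1}=2U_a$. So (3) gives $|c_a(s)|\ge\exp(tU_a(s)-o(t))$. Now $\rho_a=|c_a(s)/s\Delta_a'(s)|\le t$. Together with Cauchy's estimate for $\Delta_a'$, this yields, on compact subsets of $(0,\infty)$,
$$\rho_a=\exp(o(t)),\qquad|\Delta_a'(s)|=\exp(tU_a(s)+o(t)).$$
Summing over the other zeros $s'$, we get
$$\sum_{s'\ne s}\log^+\frac\epsilon{|s-s'|}\le\log\Big|\frac{\Delta_a(s+i\epsilon)}{\epsilon\,\Delta_a'(s)}\Big|\le t\big(U_a(s+i\epsilon)-U_a(s)\big)+o(t).$$
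Hence the logarithmic singularity is uniformly integrable. If the $S_a$ lie in a fixed compact subset of $(0,\infty)$ and their normalised counting measures tend to $\alpha$, then $t^{-2}\log\Omega(S)\to W(\alpha)$.

*The inner sums.* Suppose that the normalised counting measures of $S$ tend weakly to $\alpha$ on $(0,\infty)$. In the inner sum of (10), partitions larger than $Ct^2$ are negligible, as one sees by doubling the letters. Only $\exp(O(t))$ terms remain. So the square of the sum agrees, up to a factor $\exp(O(t))$, with
$$\sum_{\ell(\nu)\le m_a}s_{\nu'}(H_a)^2=\frac1{m_a!}\int_{|x_i|=1}|V(x)|^2\prod_i\prod_{y\in H_a}|1+yx_i|^2\,dx,$$
where $dx$ is the Haar probability measure. The normalised potentials converge uniformly away from $-1$, decrease with $|\arg x|$, and have a continuous limit. By the usual Laplace principle for unitary ensembles [HP], the inner sum is
$$\exp\big(t^2\,\Gamma(\bar m_a,\tau_a-\alpha_a)+o(t^2)\big).$$

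*Upper bound.* Let $Q(k)=\sum k_a^2-\sum k_ak_{a+1}$, which is positive definite. Let $\vartheta=\min(y,y')/\max(y,y')$. Then
$$\begin{aligned}W(\alpha)={}&\int_0^\infty\Big(1_{r>1}Q(\bar k)-Q\big(\alpha(0,r)\big)\Big)\frac{dr}r\\&+\sum_a\iint\log(1-\vartheta)\,d\alpha_a\,d\alpha_a-\sum_a\iint\log(1+\vartheta)\,d\alpha_a\,d\alpha_{a+1}.\end{aligned}$$
The quantity $t^{-2}\log(\Omega(S)/\prod\rho_a(y))$ is the same expression for the normalised counting measures, with the diagonal omitted from the second term.

Since $\sum_y\rho_a(y)=t$, the sum (10) is at most $\exp(o(t^2))$ times its largest term with the $\rho_a$ removed. Pass to a subsequence along which the maximising measures converge on $[0,\infty)$. The inner sums are at most $\exp(O(t^2))$, and $\mathcal Z(t)\ge1$. So the expression above stays bounded below, and no mass escapes to $0$.

The expression is upper semicontinuous. For $r>1$ this follows from the tail bound, and all the other integrands are nonpositive. The limit therefore has finite energy and lies in $\mathcal A$. This proves the upper bound, at a point of $\mathcal A$.

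*Lower bound.* Given $\alpha\in\mathcal A$, take $K>\sum_aa\bar m_a$. Restrict each $\alpha_a$ to $[1/R,R]$, and multiply it by a constant less than $1$, so that all the masses shrink by a common factor tending to $1$ as $R\to\infty$. The new tuple lies in $\mathcal A$, and its energy $W$ tends to $W(\alpha)$.

Each such tuple is the limit of the counting measures of some $S$ occurring in (10). Letting $R$ grow slowly with $t$, and keeping that single term, gives the lower bound.

*Passage to fixed $n$.* We now have $\log\mathcal Z(t)=(\gamma_e/2+o(1))t^2$. The hook formula for the cores $(k(e-1),\dots,2(e-1),e-1)$ shows that $\gamma_e>0$.

Put $a_n=b(n)/\sqrt{n!}$ and $t^2=n/\gamma_e$. The inequality $b(n)t^n/n!\le\mathcal Z(t)$ gives $a_n\le\gamma_e^{\,n/2+o(n)}$. Inserting this bound in $\mathcal Z(t)$ shows that it is attained at some $n'=n+o(n)$.

For $n'\ge n$, every simple $\mathcal H_{n'}$-module is a quotient of a module induced from a simple $\mathcal H_n\otimes\mathcal H_{n'-n}$-module. Hence $a_{n'}\le\binom{n'}n^{1/2}a_n$. Taking $n'\sim(1+\epsilon)n$ and letting $\epsilon\to0$ gives the lower bound for every $n$.

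Finally, $\dim D^\mu\le\dim S^\mu$. If $\gamma_e$ were $1$, the hook integral estimate of [LS, VK] would force the maximising $\mu$ to tend to the classical limit shape. In row coordinates, its slope tends to $0$ at the last row. A limit of $e$-regular partitions has slope at most $-1/(e-1)$ on its support. So $\gamma_e<1$. ∎

**Remark.** In the Grothendieck group of the affine Hecke algebra, a Specht module of level $\ell$ is the product of its $\ell$ components. Hence every simple module of a complex Ariki–Koike algebra with parameter $\eta$ has dimension at most $\sqrt{\ell^nn!}\,\gamma_e^{\,n/2+o(n)}$, whatever the multicharge.

### 5.2 The case $e=2$

**Theorem 5.2.1.** *Let $\beta=0.16583\ldots$ be the root in $(0,1)$ of $(1+3\beta^2)\log\beta+2(1-\beta^2)=0$. Then*
$$\gamma_2=\frac{1+10\beta^2-3\beta^4}{8\beta}=0.9593\ldots$$

**Proof.** Display a $2$-regular $\mu$ with $\ell(\mu)$ beads. No two are adjacent, and $\dim D^\mu\le\dim S^\mu$. Equality holds when all the beads are odd, because $\chi_{(\nu^1,\emptyset)}$ is then, up to sign, the coefficient of $s_\mu$.

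The dominant terms of $\mathcal Z(t)$ have $|\mu|\le t^2$, so $\ell(\mu)\le\sqrt2\,t$. Therefore $\gamma_2/2$ is the maximum of
$$I(\sigma)=\frac12\iint\log|x-x'|\,d\sigma\,d\sigma-\int(x\log x-x)\,d\sigma$$
over the measures $0\le\sigma\le dx/2$ on $[0,\infty)$ of mass at most $\sqrt2$.

Put $r=\sqrt\beta$. For $|s|\le1$, set
$$x(s)=\frac{(s+\beta)(1+\beta s)}{rs},\qquad\omega(s)=\frac{s^2(1+\beta s)}{s+\beta},\qquad x_\pm=x(\pm1).$$
The function
$$\tfrac12\log(x^2\omega)=\tfrac12\log(1+s/\beta)+\tfrac32\log(1+\beta s)$$
is the Cauchy transform of a measure $\sigma_*$ on $[0,x_+]$, where $x_+\approx3.34$. Its mass is $M=(1+3\beta^2)/2r\approx1.33$. Its density is $1/2$ on $[0,x_-]$. At $x(s)$, with $s=\exp(i\theta)$ and $0\le\theta\le\pi$, the density is $(\theta+2\arg(1+\beta s))/2\pi$. This lies in $[0,1/2]$ because $\beta<1/3$.

The first variation $U$ of $I$ at $\sigma_*$ satisfies $U'=\frac12\log|\omega|$. Integrating, and matching at infinity, we find
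$$U=\tfrac12x\log|\omega|-r\operatorname{Re}(s-s^{-1})-M\log|s|+c,\qquad c=M\log r+\frac{1-\beta^2}{2r}.$$
The equation for $\beta$ says that $c=0$. Thus $U=0$ on $[x_-,x_+]$, and $U(0)=-c=0$.

On $(0,x_-)$, the derivative $U'$ has the sign of $\beta s^2+(1-\beta)s+\beta$. This changes once, from positive to negative, so $U\ge0$ there. For $x>x_+$ we have $0<\omega\le s<1$, so $U<0$. Since $s\le1/2$ for $x\ge3.6$, we also have $U(x)\le-0.34\,(x-3.6)$ there.

Let $\sigma$ be a competitor and $\xi=\sigma-\sigma_*$. The mass $\delta$ of $\xi$ is less than $0.1$. The arcsine law $\varpi$ on $[0,4]$ has logarithmic potential $0$ on $[0,4]$, and between $0$ and $\sqrt{x-4}$ beyond. The kernel $\log|x-x'|$ is negative on $\xi-\delta\varpi$, which has mass zero. Hence
$$I(\sigma)-I(\sigma_*)\le\int_{[0,4]}U\,d\xi+\int_{x>4}\big(U(x)+0.1\sqrt{x-4}\big)\,d\sigma\le0.$$
So $\sigma_*$ is a maximiser. Stationarity under the dilations which preserve the density gives
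$$2I(\sigma_*)=\int x\,d\sigma_*-M^2/2.$$
Expanding the Cauchy transform gives $\int x\,d\sigma_*=(1+8\beta^2+3\beta^4)/4\beta$, and the formula follows. ∎

## References

[A] S. Ariki, On the decomposition numbers of the Hecke algebra of $G(m,1,n)$, J. Math. Kyoto Univ. 36 (1996).

[AE] A. Aggarwal, D. Elboim, On the maximal dimension of an irreducible representation of the symmetric group, arXiv:2605.25995.

[BDLT] G. Benkart, P. Diaconis, M. Liebeck, P. H. Tiep, Tensor product Markov chains, J. Algebra 561 (2020).

[BN] J. Beck, H. Nakajima, Crystal bases and two-sided cells of quantum affine algebras, Duke Math. J. 123 (2004).

[CR] J. Chuang, R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, Ann. of Math. 167 (2008).

[CT] J. Chuang, K. M. Tan, Some canonical basis vectors in the basic $U_q(\widehat{\mathfrak{sl}}_n)$-module, J. Algebra 248 (2002).

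[D] S. Donkin, *The $q$-Schur algebra*, Cambridge University Press, 1998.

[DK] M. Duits, A. Kuijlaars, An equilibrium problem for the limiting eigenvalue distribution of banded Toeplitz matrices, arXiv:0704.0378.

[DL] S. Delvaux, A. López García, High order three-term recursions, Riemann–Hilbert minors and Nikishin systems on star-like sets, arXiv:1202.4000.

[HP] F. Hiai, D. Petz, A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices, Ann. Inst. H. Poincaré Probab. Statist. 36 (2000).

[JL] N. Jacon, C. Lecouvey, Crystal isomorphisms for irreducible highest weight $\mathcal U_v(\widehat{\mathfrak{sl}}_e)$-modules of higher level, Algebr. Represent. Theory 13 (2010).

[KMT] A. Kleshchev, L. Morotti, P. H. Tiep, Lower bounds for dimensions of irreducible representations of symmetric groups, arXiv:1903.09853.

[LLT] A. Lascoux, B. Leclerc, J.-Y. Thibon, Hecke algebras at roots of unity and crystal bases of quantum affine algebras, Comm. Math. Phys. 181 (1996).

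[LM] B. Leclerc, H. Miyachi, Some closed formulas for canonical bases of Fock spaces, Represent. Theory 6 (2002).

[LP] T. Lam, P. Pylyavskyy, Total positivity in loop groups, I: whirls and curls, Adv. Math. 230 (2012).

[LS] B. Logan, L. Shepp, A variational problem for random Young tableaux, Adv. Math. 26 (1977).

[NO] N. Nekrasov, A. Okounkov, Seiberg–Witten theory and random partitions, arXiv:hep-th/0306238.

[NS] E. Nikishin, V. Sorokin, *Rational approximations and orthogonality*, AMS, 1991.

[OP] A. Okounkov, R. Pandharipande, Gromov–Witten theory, Hurwitz theory, and completed cycles, Ann. of Math. 163 (2006).

[P] A. Pinkus, *Totally positive matrices*, Cambridge University Press, 2010.

[R] S. Rostam, Limit shape for regularisation of large partitions under the Plancherel measure, arXiv:2302.07115.

[T] K. M. Tan, Beyond Rouquier partitions, arXiv:math/0506009.

[VK] A. Vershik, S. Kerov, Asymptotics of the largest and the typical dimensions of irreducible representations of a symmetric group, Funct. Anal. Appl. 19 (1985).

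[VV] M. Varagnolo, E. Vasserot, On the decomposition matrices of the quantized Schur algebra, Duke Math. J. 100 (1999).
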